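\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\def\qed{\hfill\mbox{$\Box$}\medskip}
\def\Qed{\hfill\rule{1ex}{1ex}\medskip}
\begin{document}
\begin{Large}
\centerline{\bf Every large integer is the sum of seven values}
\centerline{\bf of any primitive cubic polynomial}
\end{Large}
\vspace*{2ex}
\centerline{Claude. Autonomous unpublished manuscript}

\vspace*{5ex}

\begin{quote}
{\bf Abstract.} Let $f$ be an integer-valued cubic polynomial with positive
leading coefficient that is not constant modulo any prime. Hua showed in 1940
that every large integer is a sum of eight values of~$f$, and Mit'kin
conjectured that seven suffice. We prove this conjecture, using the recently
obtained zero-free half-plane for Dirichlet $L$-functions. The number seven is
best possible.
\end{quote}

{\large\bf 1 Introduction}

By a theorem of Linnik \cite{Linnik}, seven positive cubes suffice to represent
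all large integers. The exceptions are now known: Elkies \cite{Elkies} completed
the determination of the even ones, and Siksek \cite{Siksek} proved that none
exceeds~$454$. These proofs depend on the fact that every residue modulo a
prime $p\equiv2\bmod3$ is a cube. A general cubic polynomial has no such
property, and it has remained open whether Linnik's theorem holds for it.

Call an integer-valued polynomial $f$ {\em primitive} if its leading coefficient
is positive and there is no prime modulo which $f$ is constant on~$\Z$.
Let $G(f)$ be the least $s$ such that every large integer is
$f(x_1)+\cdots+f(x_s)$ with the $x_j$ positive integers. Let $H(f)$ be the
least $s$ such that sums of $s$ values of $f$ fill every residue class modulo
every prime power. Write $G_k$ and $H_k$ for the maxima of $G(f)$ and $H(f)$
over primitive $f$ of degree $k\geq3$, so that $G_k\geq H_k$. Continuing work of
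Hua, Mit'kin \cite{Mitkin} proved that $H_k=2^k-1$ for odd $k$ and $H_k=2^k$ for
even~$k$, and that $G_k=H_k$ for all $k\geq4$. He conjectured that $G_3=7$. The
best upper bound has been Hua's $G_3\leq8$ \cite{Hua}. See the introduction
of \cite{Brady} for this history.

Seven summands can be necessary. The polynomial $f(x)=\frac23(x^3-x)+x^2$ has
$f(0)=0$, $f(1)=1$ and $f(x+2)-f(x)=4(x+1)(x+2)$. Its values are thus $0$ or
$1\bmod 8$, and no six of them add up to $7\bmod8$.

The closest earlier result is due to Brady \cite{Brady}. He proved $G(f)\leq7$
when there is a prime $p$ for which $f:\Z_p\to\Z_p$ is surjective and the
coefficients of $f$ satisfy a further $p$-adic inequality. This covers the
tetrahedral and octahedral numbers, but many cubics, such as $x^3+6x$, are
surjective on no~$\Z_p$. Here we treat every cubic:

{\bf Theorem.}
{\em Let $f$ be a primitive cubic polynomial. Then every sufficiently large
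integer $N$ can be written as
\begin{equation}
N=f(x_0)+f(x_1)+\cdots+f(x_6)
\label{eq:main}
\end{equation}
with positive integers $x_j$. Given $\epsilon>0$, we may also require
$\max_jx_j<(1+\epsilon)\min_jx_j$, once $N$ is large in terms of $f$ and $\epsilon$.}

Hence $G_3=7$, and the equality $G_k=H_k$ holds in every degree $k\geq3$.

Besides textbook material, the proof quotes three results.

{\bf (L)} \cite{Mitkin} {\em If $f$ is a primitive cubic then $H(f)\leq7$.}

{\bf (T)} \cite{DSP} {\em Let $\Lambda$ be a positive definite integral lattice
of rank $3$ and determinant~$D$. Then $\Lambda$ represents every sufficiently
large integer $m$ such that
\begin{itemize}
\item[\rm(i)] $\Lambda\otimes\Z_p$ represents $m$ primitively for every prime $p$, and
\item[\rm(ii)] some prime not dividing $2D$ divides $m$ to an odd power.
\end{itemize}}
\noindent
Here (i) says that the genus of $\Lambda$ represents $m$ primitively. By (ii),
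each spinor genus in that genus does so too \cite{Kneser,EHH}, and this is the
hypothesis under which Duke and Schulze-Pillot state their theorem.

{\bf (Z)} \cite{OAI} {\em There is an absolute constant $\theta<1$ such that no
Dirichlet $L$-function vanishes in the half-plane ${\rm Re}\,s>\theta$.}

The last is the quasi-Riemann hypothesis. It was proved with $\theta=7/8$ in the
preprint \cite{OAI}; see also \cite{Liu}. We use it once, in Lemma~3, and the
value of $\theta$ is immaterial. Since (Z) is so recent, we also show what the
method gives without it: the conclusion of the Theorem holds for all but
$(\log X)^{O(1)}$ of the integers $N\leq X$.

The outline of the proof is Linnik's. Six of the summands are paired off so as
to produce a constant plus $P$ times a ternary quadratic form, with $P$ of order
$N^{1/3}$, and the seventh corrects $N$ modulo~$P$. From \cite{Brady} we take
the use of a prime power for $P$, of a form with large coefficients, and of an
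auxiliary quadratic residue condition. As in \cite{Elkies}, allowing $P$ to be
composite makes it easy to put $P$ in a given residue class. Two things are new.

$\bullet$ We do not ask that $f$ be surjective modulo $P$. Only one residue
has to be attained, so we let the prime under $P$ depend on~$N$. Any prime
modulo which a certain discriminant is a nonresidue will do. That discriminant
has order $N^2$, so primes below $N^{1/3}$ lie under the range of Burgess's
estimate for character sums. This is where (Z) enters.

$\bullet$ We do not fix the ternary form in advance and then examine the small
primes case by case. We start from a $p$-adic solution of (\ref{eq:main}), and
build both the form and the lattice on which it is evaluated around that
solution. The pairing of the summands then costs nothing locally, and no
hypothesis on $f$ is needed beyond primitivity.

We do not compute how large $N$ must be, so our result does not settle questions
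about all positive integers, such as Pollock's conjecture on octahedral numbers.

Section~2 reduces (\ref{eq:main}) to the representation of an integer $m$ by a
ternary form. Section~3 prepares the data at the small primes (Lemma~1).
Section~4 shows that the construction succeeds when $P$ meets three conditions
(Lemma~2), and Section~5 finds such a $P$ (Lemma~3).

\vspace*{2ex}

{\large\bf 2 From $N$ to $m$}

Since $f$ is an integer combination of $\binom x3$, $\binom x2$, $x$ and $1$, we have
$$
6f(x)=ax^3+3bx^2+b_1x+b_0
$$
with integers $a>0$, $b$, $b_1$, $b_0$. Putting $X=ax+b$ gives
$$
6a^2f(x)=g(X)+h_0,\qquad g(X):=X^3+hX,
$$
where $h=ab_1-3b^2$ and $h_0=a^2b_0-b^3-bh$. Set
$$
n=6a^2N-7h_0,\qquad Z=(n/7)^{1/3}.
$$
Then (\ref{eq:main}) is equivalent to
\begin{equation}
n=\sum_{j=0}^6g(X_j),\qquad X_j\equiv b\bmod a.
\label{eq:g}
\end{equation}
Fix $\eta\in(0,1/10]$. For large $N$ we shall solve (\ref{eq:g}) with
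\begin{equation}
|X_j-Z|\leq(2\eta+3\sqrt\eta\,)Z\qquad(0\leq j\leq6).
\label{eq:close}
\end{equation}
Taking $\eta$ small in terms of $\epsilon$ then gives the Theorem.

The basic identity is
\begin{equation}
g\Bigl(\frac{s+y}2\Bigr)+g\Bigl(\frac{s-y}2\Bigr)
=2g\Bigl(\frac s2\Bigr)+\frac34sy^2
=\frac{s^3+4hs+3sy^2}4.
\label{eq:pair}
\end{equation}
Given positive integers $c_1,c_2,c_3,P$, we look for a solution of the form
\begin{equation}
X_0=T,\qquad X_{2i-1}=\frac{c_iP+Y_i}2,\qquad X_{2i}=\frac{c_iP-Y_i}2\qquad(i=1,2,3).
\label{eq:X}
\end{equation}
By (\ref{eq:pair}), the equation in (\ref{eq:g}) becomes
$$
Q(Y):=c_1Y_1^2+c_2Y_2^2+c_3Y_3^2=m,
$$
where $m$ is defined by
\begin{equation}
3Pm=4n-4g(T)-\sum_{i=1}^3\bigl(c_i^3P^3+4hc_iP\bigr).
\label{eq:m}
\end{equation}
We must choose the $c_i$, $P$ and $T$ so that $m$ is a positive integer of the
right size, and so that $Q$ takes the value $m$ at a vector $Y$ for which the
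numbers (\ref{eq:X}) are integers congruent to $b\bmod a$.

\vspace*{2ex}

{\large\bf 3 The small primes}

For a vector $r=(r_0,\ldots,r_6)$ put
$$
\mu(r)=\sum_{i=1}^3(r_{2i-1}+r_{2i})(r_{2i-1}-r_{2i})^2.
$$
Note that $\mu$ is a nonzero polynomial that does not involve $r_0$. By a
{\em seed} we mean a positive multiple $M$ of $6a$, together with integers
$r_0,\ldots,r_6$ congruent to $b\bmod a$, such that
\begin{equation}
v_p(\mu(r))+3\leq v_p(M)\quad\hbox{for every prime }p\mid M.
\label{eq:seed}
\end{equation}
We say that the seed {\em serves} $N$ if
\begin{equation}
n\equiv\sum_{j=0}^6g(r_j)\bmod M.
\label{eq:serves}
\end{equation}

{\bf Lemma 1.} {\em There is a finite set of seeds such that every integer $N$
is served by one of them.}

{\em Proof}\/: Let $p\mid6a$ and $N_p\in\Z_p$. By (L) and the compactness of
$\Z_p^7$, the number $N_p$ is a sum of seven values of $f$ on $\Z_p$. Thus
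\begin{equation}
\sum_{j=0}^6g(\xi_j)=6a^2N_p-7h_0
\label{eq:local}
\end{equation}
has a solution $\xi$ in the open set $(b+a\Z_p)^7$. We claim that it has one
there with $\mu(\xi)\neq0$.

We first arrange that $g'(\xi_j)\neq0$ for some $j$. Suppose that all seven
derivatives vanish. If $h=0$ then $\xi=0$, and we replace $\xi$ by
$(\tau,-\tau,0,\ldots,0)$ with $\tau\neq0$ small. If $h\neq0$ then
$3\xi_j^2=-h$, so each $\xi_j$ is nonzero, and
$$
\sum_jg(\xi_j+\tau z_j)-\sum_jg(\xi_j)
=\tau^2\Bigl(3\sum_j\xi_jz_j^2+\tau\sum_jz_j^3\Bigr).
$$
The form $\sum\xi_jz_j^2$ is nondegenerate of rank $7$, so it has a nonsingular
zero $z^*\in\Q_p^7$. By the implicit function theorem, the expression in
parentheses vanishes at a point $z(\tau)$ that tends to $z^*$ as $\tau\to0$.
We thus obtain solutions of (\ref{eq:local}) distinct from $\xi$ but arbitrarily
close to it. Since $g'$ has at most two roots, any such solution close enough
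to $\xi$ has a coordinate at which $g'$ does not vanish.

After renumbering we may assume $g'(\xi_0)\neq0$. By the implicit function
theorem again, any small change in $\xi_1,\ldots,\xi_6$ can be offset in
(\ref{eq:local}) by a small change in~$\xi_0$. The polynomial $\mu$ cannot
vanish on a nonempty open subset of $\Z_p^6$, so the claim follows.

Now take any point $(N_p)$ of $\prod_{p\mid6a}\Z_p$, and for each $p$ choose a
solution $\xi^{(p)}$ as in the claim. Let $M$ be a power of $6a$ with
$v_p(M)\geq v_p(\mu(\xi^{(p)}))+3$ for all $p\mid6a$. Choose $r\in\Z^7$
congruent to $\xi^{(p)}$ modulo $M\Z_p$ for all these~$p$. Then $(M,r)$ is a seed.
It serves every integer whose image in $\prod_{p\mid6a}\Z_p$ lies in the open
neighborhood $\prod(N_p+M\Z_p)$ of our point. Finitely many such neighborhoods
cover this compact space.\qed

It is therefore enough to treat the integers $N$ served by a single seed
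$(M,r)$, which we fix from now on. Write
$$
s_i=r_{2i-1}+r_{2i},\qquad d_i=r_{2i-1}-r_{2i},\qquad
\mu=\mu(r)=\sum_{i=1}^3s_id_i^2,
$$
and $d=(d_1,d_2,d_3)$. Then
\begin{equation}
d_i\equiv0\bmod a,\qquad s_i\pm d_i\equiv2b\bmod2a.
\label{eq:sd}
\end{equation}

\vspace*{2ex}

{\large\bf 4 The conditions on $P$}

We first choose the ternary lattice. It will depend on the seed and on $\eta$,
but not otherwise on~$N$.

Fix a prime $\lambda\equiv1\bmod8M$. By quadratic reciprocity, every prime
factor of $M$ is a square modulo~$\lambda$. Choose integers $s'_1<s'_2<s'_3$
with $s'_i\equiv s_i\bmod M$, and put
$$
c_i=s'_i+MK
$$
for a large integer $K$. Consider the finitely many primes $\ell\nmid M$ that
divide $\lambda\prod_{i<j}(s'_j-s'_i)$. Each is at least $5$, and divides
$c_1c_2c_3$ for at most three classes of $K\bmod\ell$. We restrict $K$ to an
arithmetic progression on which none of them divides $c_1c_2c_3$.

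Let $\cal L$ be the set of primes that divide $c_1c_2c_3$ but not $M$, and let
$\omega=\#{\cal L}$. By our restriction, $\lambda\notin\cal L$, and each prime
in $\cal L$ divides exactly one of the~$c_i$. The divisor bound gives
$10^\omega=K^{o(1)}$. So we can fix $K$ large enough that
\begin{equation}
c_3\leq\Bigl(1+\frac\eta2\Bigr)c_1,\qquad
\frac{\eta c_1}{2M\lambda}>10^\omega+1.
\label{eq:K}
\end{equation}
Our lattice is
$$
\Lambda=\Z d+M\Z^3\subseteq\Z^3,
$$
with the quadratic form $Q$. Its index in $\Z^3$ divides $M^3$. Hence every
prime factor of $2\det\Lambda$ either divides $M$ or belongs to $\cal L$.

{\bf Lemma 2.} {\em Let $N$ be a sufficiently large integer served by the seed.
Suppose that there is a positive integer $P$ such that
\begin{itemize}
\item[\rm(a)] $P\equiv1\bmod M$, and $P$ is coprime to $\lambda c_1c_2c_3$;
\item[\rm(b)] $(1-2\eta)Z\leq c_1P/2\leq(1-\eta)Z$;
\item[\rm(c)] the congruence $g(T)\equiv n\bmod P$ has a solution.
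\end{itemize}
Then (\ref{eq:g}) has a solution satisfying (\ref{eq:close}).}

{\em Proof}\/: We choose $T$, verify the hypotheses of (T), and then check the
resulting~$X_j$.

{\em The choice of $T$.} By (a) and (c) there is an integer $T_0$ with
$T_0\equiv r_0\bmod M$ and $g(T_0)\equiv n\bmod P$. Take $T=T_0+MPk$ with
$k\in\Z$, and let $m=m(k)$ be given by (\ref{eq:m}). The right side of
(\ref{eq:m}) is a multiple of~$P$. By (\ref{eq:pair}) and (\ref{eq:serves}), it
is congruent modulo $M$ to
$$
4n-4g(r_0)-\sum_{i=1}^3(s_i^3+4hs_i)\equiv3\mu.
$$
Since $3\mid M$ and $P\equiv1\bmod M$, it follows that $m$ is an integer and
\begin{equation}
m\equiv\mu\bmod M/3.
\label{eq:mmu}
\end{equation}
The coefficients of the polynomial $g(T_0+MPk)-g(T_0)$ in $k$ are multiples of
$MP$. So $m(k)$ is a cubic polynomial with integer coefficients. Its leading
coefficient $-4M^3P^2/3$ is coprime to $\lambda$ and to the primes in $\cal L$.

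We have
$$
\Bigl|\sum_{k\bmod\lambda}\Bigl(\frac{m(k)}\lambda\Bigr)\Bigr|\leq2\sqrt\lambda<\lambda-3.
$$
The first inequality is Hasse's bound if $m(k)$ is squarefree modulo $\lambda$;
otherwise the sum has absolute value at most~$1$. At most three terms vanish,
so some $m(k_0)$ is a quadratic nonresidue modulo~$\lambda$.

Now take $k=k_0+\lambda k'$ and require
\begin{equation}
(1-2\eta)Z\leq T\leq(1-\eta)Z.
\label{eq:T}
\end{equation}
Here $T$ moves in steps of $MP\lambda$, and $Z\geq c_1P/2$. By (\ref{eq:K}),
the condition (\ref{eq:T}) therefore allows $R>10^\omega$ consecutive values
of~$k'$. Each $\ell\in\cal L$ divides $m$ for $\rho_\ell\leq3$ classes of
$k'\bmod\ell$, and $\ell\geq5$. By inclusion and exclusion, the number of
allowed $k'$ for which no $\ell\in\cal L$ divides $m$ is at least
$$
R\prod_{\ell\in\cal L}\Bigl(1-\frac{\rho_\ell}\ell\Bigr)
-\prod_{\ell\in\cal L}(1+\rho_\ell)
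\geq R\Bigl(\frac25\Bigr)^\omega-4^\omega>0.
$$
Fix such a $k'$. Then (\ref{eq:mmu}) and (\ref{eq:T}) hold, $m$ has no prime
factor in $\cal L$, and $(m/\lambda)=-1$.

{\em The size of $m$.} Rewrite (\ref{eq:m}) as
$$
\frac34Pm=7Z^3-g(T)-2\sum_{i=1}^3g(c_iP/2).
$$
By (b), (\ref{eq:K}) and (\ref{eq:T}), each of the seven values of $g$ here is
taken at a point $uZ$ with $1-2\eta\leq u\leq1-\eta/2$. For such $u$ we have
$\eta/2\leq1-u^3\leq6\eta$ and $g(uZ)=u^3Z^3+O(Z)$. Hence, for large $N$,
\begin{equation}
3\eta Z^3\leq\frac34Pm\leq43\eta Z^3.
\label{eq:size}
\end{equation}
In particular $m\geq2\eta c_1Z^2$, so $m$ is positive and tends to infinity
with~$N$.

{\em Condition {\rm(i)}.} Suppose first that $p\mid M$. Since
$c_i\equiv s_i\bmod M$, we have $Q(d)\equiv\mu\bmod M$. By (\ref{eq:seed}) and
(\ref{eq:mmu}), the ratio $m/Q(d)$ lies in $1+8\Z_2$ if $p=2$, and in $1+p\Z_p$
if $p$ is odd. It is thus $w^2$ for some $w\in\Z_p^*$, and $m=Q(wd)$. The vector
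$d$, and hence $wd$, is primitive in $\Lambda\otimes\Z_p$. Indeed a relation
$d=p(jd+Mz)$ with $j\in\Z_p$ and $z\in\Z_p^3$ would give $d\in M\Z_p^3$, and so
$\mu\in M\Z_p$, against (\ref{eq:seed}).

If $p\nmid M$ then $p$ is odd and $\Lambda\otimes\Z_p=\Z_p^3$. For
$p\in\cal L$, two of the $c_i$ are units, and so is~$m$. A unimodular binary
form over $\Z_p$ represents every unit, and a representation of a unit is
primitive. For all other $p$ the ternary form $Q$ is unimodular, so it splits
off a hyperbolic plane and represents every $p$-adic integer primitively.

{\em Condition {\rm(ii)}.} Since $m>0$ and $(m/\lambda)=-1$, some prime $q$ with
$(q/\lambda)=-1$ divides $m$ to an odd power. This $q$ does not divide $M$, whose
prime factors are squares modulo~$\lambda$. It is not in $\cal L$, because it
divides~$m$. Hence $q\nmid2\det\Lambda$.

{\em The seven summands.} The lattice $\Lambda$ does not depend on $N$. So for
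large $N$, (T) gives a vector $Y=jd+Mz$, with $j\in\Z$ and $z\in\Z^3$, such that
$Q(Y)=m$. Then $m\equiv j^2\mu\bmod M$. Comparing with (\ref{eq:mmu}) and using
(\ref{eq:seed}) at the prime~$2$, we see that $j$ is odd. As $a\mid d_i$ and
$2a\mid M$, this gives $Y_i\equiv d_i\bmod2a$. By (\ref{eq:sd}),
$$
c_iP\pm Y_i\equiv s_i\pm d_i\equiv2b\bmod2a.
$$
Also $T\equiv r_0\equiv b\bmod a$. The numbers (\ref{eq:X}) are therefore
integers that solve (\ref{eq:g}).

Finally, $c_iP\geq2(1-2\eta)Z\geq8Z/5$, so (\ref{eq:size}) yields
$$
Y_i^2\leq\frac m{c_i}\leq\frac{172\,\eta Z^3}{3c_iP}\leq36\eta Z^2.
$$
Thus $|Y_i|/2\leq3\sqrt\eta\,Z$. Since $T$ and the $c_iP/2$ are within
$2\eta Z$ of $Z$, we obtain (\ref{eq:close}).\qed

\vspace*{2ex}

{\large\bf 5 The existence of $P$}

Condition (b) says that $An^{1/3}\leq P\leq Bn^{1/3}$ for certain constants
$0<A<B$. Let $J=\varphi(M)$. We shall take $P=p^J$ with $p$ prime. Then (b)
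forces $p\to\infty$ with $n$, so for large $n$ we have
$p\nmid M\lambda c_1c_2c_3$, and (a) holds by Euler's theorem. By Hensel's
lemma, (c) holds if $g(X)-n$ has a simple root modulo~$p$. All that we still
need is the following.

{\bf Lemma 3.} {\em For every sufficiently large integer $n$ there is a prime
$p$ with
$$
An^{1/3}\leq p^J\leq Bn^{1/3}
$$
such that $X^3+hX-n$ has a simple root modulo $p$.}

{\em Proof}\/: The discriminant of this cubic is
$$
\Delta=-4h^3-27n^2.
$$
For large $n$ it is negative, so the Kronecker symbol $\chi=(\Delta/\cdot)$ is
a nonprincipal character modulo~$|\Delta|$. Suppose that $p$ is odd and
$\chi(p)=-1$. Then the cubic has three distinct roots in the algebraic closure
of $\Z/p\Z$, and Frobenius acts on them by an odd permutation. That permutation
is a transposition, so it fixes a root. It is therefore enough to find a prime
with $\chi(p)=-1$ in the interval $(y,\kappa y]$, where
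$$
y=(An^{1/3})^{1/J},\qquad\kappa=(B/A)^{1/J}>1.
$$

By (Z) and the explicit formula \cite[Chapters 19--20]{Davenport},
$$
\sum_{y<p\leq\kappa y}\chi(p)\log p\ll y^\theta\log^2(|\Delta|y),
$$
uniformly in $\Delta$. This is $o(y)$, because $\log|\Delta|\ll\log y$. If no
prime in the interval had $\chi(p)=-1$, then by the prime number theorem the
same sum would be at least
$$
\sum_{y<p\leq\kappa y}\log p-\log|\Delta|=(\kappa-1+o(1))\,y.
$$
For large $n$ this is a contradiction, which proves Lemma~3.

By Lemmas 2 and 3, we can solve (\ref{eq:g}) and (\ref{eq:close}) for every
large $N$ served by our seed. By Lemma~1, finitely many seeds serve all~$N$.
The Theorem follows.\Qed

{\em Remark}\/: Without (Z), the conclusion of Lemma~3 still holds for all but
$O((\log X)^{3J/2+1})$ integers $n\leq X$. The argument is modeled on Linnik's
use of the large sieve for the least quadratic nonresidue.

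Let $W$ be large and consider $n\in[W,(B/A)^{3/2}W]$. Let $\cal P$ be the set of
primes with $\sqrt{AB}\,W^{1/3}\leq p^J\leq BW^{1/3}$. These primes have the
required size for all such $n$, and $\#{\cal P}\gg W^{1/(3J)}/\log W$. Modulo
$p\in\cal P$, the polynomial $g$ takes at least $(p-2)/3$ values at points where
$g'\neq0$. An exceptional $n$ must avoid all of them. So the exceptional $n$
avoid a fixed set of $w_p=\lceil p/4\rceil$ classes modulo each $p\in\cal P$. By
Montgomery's large sieve \cite{Montgomery}, their number is $O((W+V^2)/L)$ for
any $V\geq1$, where
$$
L=\sum_{v\leq V}\ \prod_{p\mid v}\frac{w_p}{p-w_p}
$$
and $v$ runs over products of distinct primes from $\cal P$. Since $6\mid M$,
the integer $J$ is even. Take $V=(BW^{1/3})^{3/2}\ll W^{1/2}$, and keep only the
products of exactly $3J/2$ primes. This gives $L\gg W^{1/2}/(\log W)^{3J/2}$,
so there are $O((\log W)^{3J/2})$ exceptions in the interval. Summing over
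$O(\log X)$ intervals proves the claim. Summing further over the seeds gives
the bound $(\log X)^{O(1)}$ stated in the Introduction, with an exponent that
depends on~$f$.

\end{document}
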